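\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}\newcommand{\KK}{\mathbb K}\newcommand{\kk}{\Bbbk}
\newcommand{\A}{\mathcal A}\newcommand{\N}{\mathcal N}\newcommand{\m}{\mathfrak m}
\newcommand{\bt}{\mathbf t}\newcommand{\pt}{\mathrm{pt}}
\newcommand{\tn}{\widetilde\nabla}\newcommand{\Ot}{\widetilde O^+}
\DeclareMathOperator{\ord}{ord}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rank}

\title[Tyurin degenerations and $K3$-fibred mirrors]{Tyurin degenerations, modular
Landau--Ginzburg models and $K3$-fibred mirrors}
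\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct the mirrors predicted by Doran, Harder and Thompson for Calabi--Yau
threefolds with a Tyurin degeneration, assuming only that the lattice polarizing the
double surface has rank at most $16$. We prove that the relative Gromov--Witten
invariants of each quasi-Fano component define a disc in a moduli space of $K3$
surfaces. The degeneration formula glues the two discs to a rational curve. The result
is an algebraic family of $K3$-fibred threefolds, Calabi--Yau away from possible
multiple fibres, whose periods compute the genus zero Gromov--Witten invariants of
the original threefold. No toric or positivity hypothesis is used.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the conjecture of \cite{DHT} in dimension three. Let $X$ be a
smooth projective threefold with $K_X=0$ and $h^1(\mathcal O_X)=0$. A \emph{Tyurin
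degeneration} of $X$ is a projective semistable degeneration to $X_1\cup_DX_2$, where
$D$ is a $K3$ surface, anticanonical in both components, and
$H^{>0}(X_i,\mathcal O)=0$. Such components are called \emph{quasi-Fano}. Let
$L\subset H^2(D,\Z)$ be the primitive lattice spanned by the restrictions of
$H^2(X_1,\Z)$ and $H^2(X_2,\Z)$, and let $U$ be the hyperbolic plane.

\begin{conjecture}[\cite{DHT}]
The Landau--Ginzburg (LG) models of $(X_1,D)$ and $(X_2,D)$ glue to a mirror of $X$,
which is fibred over $\PP^1$ by $K3$ surfaces mirror to $D$.
\end{conjecture}

The statement refers to three mirrors, and part of the problem is to show that they
exist. For toric complete intersections they are given by explicit equations. In that
case Doran, Kostiuk and You \cite{DKY1,DKY2} proved that the generalized functional
invariants and the periods glue. At the end of \cite{DKY2} they conjecture that
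periods glue for all Tyurin degenerations, as a consequence of the degeneration
formula in Gromov--Witten theory.

We construct the mirrors from the Gromov--Witten invariants. Let $(Y,D)$ be a
quasi-Fano threefold with an anticanonical $K3$ surface. Its relative invariants define
a series $\bt(y)$ with values in $H^2(D)$ and a superpotential $W(y)$. We view $\bt$ as
a map from an annulus to a neighbourhood of a cusp in the moduli space of mirror $K3$
surfaces. The first theorem says that this map extends over the disc with coordinate
$W$. The extension is the generalized functional invariant of the LG model.

\begin{theorem}[=Theorem \ref{thm:mod}]\label{thm:A}
Let $L\subset\operatorname{Pic}(D)$ be a primitive lattice of rank at most $16$
containing the image of $H^2(Y,\Z)$. For every holomorphic modular form $\Phi$ of weight
$n$ for the discriminant kernel $\Ot(U\oplus L)$, the series
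$\Phi(\bt(y))\,(y\partial_yW)^n$ is a polynomial in $W$ to each order in the Novikov
variables.
\end{theorem}

\begin{theorem}[=Theorems \ref{thm:glue} and \ref{thm:periods}]\label{thm:B}
Suppose that $X$ has a Tyurin degeneration with $\rk L\le16$, and put $h=h^{1,1}(X)$.
There is a family of smooth projective threefolds $X^\vee$ over a complex variety
$\mathcal S$, with $K3$ fibrations $\pi\colon X^\vee\to\PP^1$ and holomorphic
$3$-forms $\Omega$, which has the following properties.
\begin{enumerate}
\item The generalized functional invariant of $\pi$ is glued from those of $(X_1,D)$
and $(X_2,D)$. If $L^\perp=U\oplus\check L$, the fibres are $\check L$-polarized, so
they are mirror to $D$ in the sense of \cite{Do}.
\item The sheaf $\pi_*K_{X^\vee}$ is freely generated by $\Omega$, and
$h^{1,0}(X^\vee)=h^{2,0}(X^\vee)=0$.
\item Let $\mathbb T$ be the transcendental local system of $\pi$. The summand
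$\mathcal H=H^1(\PP^1,j_*\mathbb T)$ of $H^3(X^\vee,\Q)$ has Hodge numbers
$(1,h,h,1)$. Its pullback by a mirror map is isomorphic, as a filtered connection, to
the quantum connection on $H^{\mathrm{ev}}(X)$, with $\Omega$ corresponding to $1$. The
Yukawa couplings agree up to a nonzero constant.
\end{enumerate}
\end{theorem}

Here the mirror map is a point of $\mathcal S$ with values in a finite extension of
the Novikov field of $X$. The components $X_i$ need not be weak Fano, $D$ need not
move, and no maximal degeneration of $X$ is assumed.

\begin{remark}
We do not treat the ranks $17$ to $20$. By (2), the divisor of $\Omega$ on a relatively
minimal model is supported on multiple fibres. That model is therefore Calabi--Yau when
it has no multiple fibre, but we do not exclude such fibres. We do not compute
$h^{1,1}(X^\vee)$ or the complement of $\mathcal H$ in $H^3(X^\vee)$. Finally, although
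our gluing of periods is derived from the degeneration formula, it does not take the
form of the Hadamard product in \cite{DKY2}.
\end{remark}

For smooth Fano threefolds, modularity of LG models is due to Golyshev \cite{Go} in
Picard rank one and to \cite{DHKOP} in general. Both rely on the classification.
Two-parameter examples of the conjecture are studied in \cite{DPS}, an approach through
the Gross--Siebert program is given in \cite{BD}, and the analogue for $K3$ surfaces is
studied in \cite{GT,DJPT}.

The source of modularity in our proof is Noether--Lefschetz theory. We move $(Y,D)$
over a compact Shimura curve. By \cite{MP,KMPS}, the quantum product of the resulting
family of $K3$ surfaces is governed by a Borcherds lift, as anticipated in \cite{HM}.
Because the family extends to $Y$, this lift becomes meromorphic in $W$, and its
derivatives then give all modular forms. This reverses the logic of \cite{KMPS}, where
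modularity of a known mirror yields the Yau--Zaslow formula. The use of loops to
organize relative invariants comes from \cite{EGH,Ka}, and the superpotential is the
theta function of \cite{GS,Yo}.

Section \ref{sec:GW} gives the relations among relative invariants. Section
\ref{sec:per} constructs the Picard--Fuchs system of the LG model. Sections
\ref{sec:mod} and \ref{sec:glue} prove Theorems \ref{thm:A} and \ref{thm:B}.

\section{Relative Gromov--Witten invariants}\label{sec:GW}

\subsection{Set-up}
Let $Y$ be a smooth projective variety and $\iota\colon D\to Y$ a smooth connected
divisor with normal class $N$. Choose $H$ with $H$ and $H-D$ ample. Let $\mathbb L$ be a
lattice containing $H_2(Y,\Z)/\mathrm{tors}$, with a degree function extending $H$. We
use Novikov monomials $Q^\beta$, for $\beta\in\mathbb L$ zero or of positive degree, and
variables $\tau\in H^{\mathrm{ev}}(Y)$ and $s_k\in H^{\mathrm{ev}}(D)$, $k\ge1$. Give
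these the weights $\deg\beta$, $1$ and $k$. Let $(\Lambda,\m)$ be the ring of series with
finitely many terms of each weight. Let $\A=\Lambda\{y^{\pm1}\}$, where braces denote
series whose coefficients tend to zero. We write $a'=y\partial_ya$, and $\oint a$ for
the coefficient of $y^0$.

Let $F(\tau,s)$ be the genus zero potential of $(Y,D)$ \cite{Li}, including its
classical term, where $s_k$ is inserted at markings of contact order $k$. Using the
Poincar\'e pairing $(\ ,\ )$, put
\[
t=-N\log y+\tau|_D+\sum_{k\ge1}s_ky^k+\sum_{k\ge1}k\,\frac{\partial F}{\partial s_k}\,y^{-k}.
\]

A \emph{vector} is a tangent direction $A=\gamma+\sum\delta_ky^k$ in the variables
$(\tau,s)$. We call $\gamma$ its \emph{interior part}, and call $A$ \emph{relative} if
$\gamma=0$. Subscripts denote derivatives. They are extended multilinearly to vectors
with variable coefficients tending to zero. Let $S_A$ and $S_{AB}$ be the primitives of
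$t_A$ and $t_{AB}$ given by $y^k\mapsto y^k/k$ and $1\mapsto\log y$. By symmetry of
second derivatives,
\begin{equation}\label{eq:pair}
\oint(S_C,t_A)=F_{C\gamma}\qquad\text{for $C$ relative.}
\end{equation}
For $C=\delta y^k$ we have $S_C=\delta y^k/k+O(y^{-1})$. Hence a series orthogonal to all
such $S_C$ is the sum of a constant and some $t_A$ with $A$ relative.

\subsection{Two relations}
Let $F_D$ be the genus zero potential of $D$, evaluated at $t+N\log y$ with $Q^\ell$
replaced by $Q^{\iota_*\ell}y^{-N\cdot\ell}$. Let $\mathfrak h$ be its Hessian and $*$
its quantum product. The divisor equation gives $\mathfrak h'=(t'*)+(N\cup)$. Sums over
$\gamma$ run over a basis of $H^{\mathrm{ev}}(Y)$, with dual basis $\gamma^\vee$.

\begin{proposition}\label{prop:rel}
For vectors $A,B$ and a relative vector $C$, there are vectors $A\circ B$ and $\hat C$,
with interior parts $\sum F_{AB\gamma}\gamma^\vee$ and
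$\varpi(C):=\sum F_{C\gamma}\gamma^\vee$, such that
\begin{align}
t_A*t_B-t'*S_{AB}&=t_{A\circ B},\label{eq:b}\\
-t'*S_C&=t_{\hat C}.\label{eq:a}
\end{align}
In particular $\oint(t'*S_B,S_C)=-(\varpi(B),\varpi(C))$ for relative $B,C$.
\end{proposition}

\begin{proof}
Consider graphs with one rubber vertex, which carries a distinguished marking and is
joined to ordinary relative vertices. Weight each edge by its contact order. In genus
zero the rubber class pushes forward to the virtual class of stable maps to $D$
\cite{JPPZ}. So if the distinguished marking has contact order $k\in\Z$ and insertion
$\delta$, the sum over these graphs is $G_k(\delta)=\oint y^k\partial_\delta F_D$. In the
notation of \cite{FWY}, for $k>0$,
\begin{equation}\label{eq:G}
\begin{gathered}
\langle\!\langle[\delta]_{-k}\rangle\!\rangle=G_{-k}(\delta),\qquad
F_{\iota_*\delta}=G_0(\delta),\\
k\langle\!\langle\bar\psi[\delta]_k\rangle\!\rangle+F_{N\delta y^k}=G_k(\delta).
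\end{gathered}
\end{equation}
The first formula is \cite[Example 5.5]{FWY}. The others are Gathmann's recursion
\cite{Ga}, which arises in Li's theory as follows. At a marking of contact order
$k\ge0$, the leading coefficient of the equation of $D$ is a section of a line bundle of
class $k\psi+\mathrm{ev}^*D$. It vanishes where the marking lies in the rubber. The
virtual class of this locus is a sum over bipartite graphs, weighted by the product of
the edge orders \cite{Li,Ka}. Graphs with two nontrivial rubber components push forward
to zero, since the components can be scaled independently. Graphs with the marking on a
trivial cylinder give $k(\psi-\bar\psi)$. The remaining graphs give $G_k$.

Let $C=\delta y^k$. Differentiate the last formula in \eqref{eq:G} by $A$ and $B$, and
remove $\bar\psi$ by the topological recursion relation \cite[Proposition 7.4]{FWY},
\[
\langle\!\langle\bar\psi C,A,B\rangle\!\rangle=\sum_{i\in\Z}\sum_\alpha
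\langle\!\langle C,[\alpha]_i\rangle\!\rangle
\langle\!\langle[\alpha^\vee]_{-i},A,B\rangle\!\rangle .
\]
Evaluating the terms with $i\ne0$ by the first formula, we obtain
\[
\oint\Big((S_C,t_A*t_B)+\mathfrak h(S_C,S_{AB}')+\mathfrak h(S_C',S_{AB})
+(S_C,NS_{AB})\Big)=\sum F_{C\gamma}F_{AB\gamma^\vee}.
\]
After integration by parts, the left side is $\oint(S_C,t_A*t_B-t'*S_{AB})$. By
\eqref{eq:pair} this proves \eqref{eq:b} up to a constant term. The constant term is
correct by $\partial_A\partial_B$ of $F_{\iota_*\delta}=G_0(\delta)$.

For relative $B,C$, integration by parts and \eqref{eq:b} give
\[
\partial_A\oint(t'*S_B,S_C)=-\oint(S_C,t_{A\circ B})-\oint(S_B,t_{A\circ C})
=-\partial_A(\varpi(B),\varpi(C)).
\]
Take $A=H$. Both $\oint(t'*S_B,S_C)$ and $\varpi(B)$ vanish at $Q=0$, so the divisor
equation gives the last assertion. This implies \eqref{eq:a}, whose constant term is
given by $\partial_C$ of $F_{\iota_*\delta}=G_0(\delta)$.
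\end{proof}

The same proof applies to the fibre classes of a morphism from $Y$ to a curve.

\subsection{The superpotential}
From now on $Y$ is a quasi-Fano threefold and $D$ is an anticanonical $K3$ surface, so
$*$ is the cup product. Let $L_Y$ be the image of $H^2(Y,\Z)$ in $H^2(D,\Z)$, and let
$L\supset L_Y$ be a nondegenerate primitive sublattice of rank $\rho$. \emph{After
differentiating, we set $\tau=0$ and restrict to $s_k\in L_\C$.} The symbols $\Lambda$ and
$\A$ now refer to these variables.

The virtual dimension equals the number of markings. Thus if $A$ and $B$ have complex
cohomological degrees $i$ and $j$, then $t_A$, $t_{AB}$ and $A\circ B$ have degrees $i$,
$i+j-1$ and $i+j$. The vectors $y^k$ of degree zero give the theta functions
$\theta_0=1$ and $\theta_k=y^k+O(y^{-1})$. By \eqref{eq:b} their closed span is a ring.
As $\theta_k\equiv y^k$ modulo $\m$, this ring is
\[
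R=\Lambda\{W\},\qquad W=\theta_1.
\]
We identify vectors of degree zero with elements of $R$. We have
$\A=\Lambda\{W^{\pm1}\}$, and the annihilator of $R$ under $\oint$ is $RW'$. By
\eqref{eq:pair}, $S_C\in RW'$ for relative $C$ of degree two. By \eqref{eq:G},
\begin{equation}\label{eq:pt}
F_{\pt,g,h}=\oint gh,\qquad F_{\iota_*\delta,g}=\oint g\,(\delta,t+N\log y)
\end{equation}
for $g,h\in R$ and $\delta\in H^2(D)$. If $v\perp L_Y$, then $\iota_*v=0$, and so
$(v,t)\in RW'$. If $v\perp L$, this series has no positive part and therefore vanishes.
Thus $t$ takes values in $L_\C$, and $t_{vy^k}\perp L$ for $v\perp L$.

Let $\kk$ be the completed fraction field of $\Lambda$. Put $R_\kk=\kk\{W\}$ and
$\A_\kk=\kk\{W^{\pm1}\}$, with fraction fields $K\subset\KK$. These are the fields of
meromorphic functions on the disc and on its boundary annulus. We will use Kronecker's
criterion:
\begin{equation}\label{eq:Kr}
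a\in\A_\kk\text{ lies in }K\iff(g,h)\mapsto\oint aghW'\text{ has finite rank on }R_\kk.
\end{equation}
Indeed, the kernel of this form is the ideal of all $g$ with $ga\in R_\kk$. The
criterion is expressed by vanishing of minors, so membership in $K\cap\A$ is preserved
when the variables $Q,s$ are specialized.

\begin{lemma}\label{lem:N}
Let $\rho\ge4$. Let $\N$ consist of all $\sigma\in L\otimes\A_\kk$ such that
$(\sigma,t')=0$ and $\oint(\sigma,t_B)=0$ for every $B$ of degree one. Then $\N$ is an
$R_\kk$-module. Each $\sigma\in\N$ is a constant plus some $S_A$ with $A$ relative, and
\[
(\sigma,t_B)\in R_\kk W',\qquad(\sigma,\tilde\sigma)\in R_\kk
\qquad(\sigma,\tilde\sigma\in\N).
\]
The space $\N_K=K\N$ is a $K$-structure on $(t')^\perp\subset L\otimes\KK$.
\end{lemma}

\begin{proof}
By \eqref{eq:b}, $gt_B\equiv t_{g\circ B}$ modulo $t'$. This gives the module structure
and the first inclusion. Choose $S_A$ with the same positive part as $\sigma$. Their
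difference is orthogonal to all relative $t_B$, so it is constant. In particular
$(\sigma,\tilde\sigma')\in R_\kk W'$. Replacing $\tilde\sigma$ by $W\tilde\sigma$ gives
the second inclusion.

As $(t',t')\ne0$, it remains to show that $\N$ spans $(t')^\perp$. Otherwise $\N$ is also
orthogonal to some $b\in L\otimes\A_\kk$ independent of $t'$. Choose a plane in $L_\C$ on
which $t'$ and $b$ are independent, and consider those $\sigma=S_A$ whose positive part
$\sigma_+$ has values in this plane. The map $\sigma_+\mapsto(b,\sigma)_{>0}$ is a
Toeplitz operator plus a completely continuous operator, and likewise for $t'$. A
nonzero element of $\A_\kk$ is a polynomial times a unit. Hence a square Toeplitz
operator with nonzero determinant is Fredholm, and so are its completely continuous
perturbations \cite{Se}.

It follows that $(t',\sigma)_{\ge0}=0$ has an infinite-dimensional space of solutions,
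of which only a finite-dimensional subspace satisfies $(b,\sigma)=0$. But by
\eqref{eq:pair} and \eqref{eq:a}, all solutions with $\varpi(A)=0$ lie in $\N$. These have
finite codimension, which is a contradiction.
\end{proof}

\section{Relative periods}\label{sec:per}

\subsection{Set-up}
Let $V=H^0(D)\oplus L_\C\oplus H^4(D)$, with the pairing
$\langle a,b\rangle=(a_1,b_1)-a_0b_2-a_2b_0$. Put
\[
\bt=(\log Q)|_D+t,\qquad\nabla=d+d\bt\,\cup,\qquad
\Omega=(1,0,0)\frac{dy}y,\qquad\omega=\frac{\Omega}{dW}.
\]
Multiplication by $e^\bt$ trivializes $\nabla$, and the components of
$e^\bt\omega=e^\bt/W'$ are the relative periods.

Call $B=a+\sum b_ky^k$ \emph{admissible} if $a\in\operatorname{Hom}(\mathbb L,\Lambda)$
and $b_k\in L\otimes\Lambda$ has weight at least $k-c$, for some constant $c$. Let $a$ act
by $Q^\beta\mapsto(a\cdot\beta)Q^\beta$. Then $B$ defines a derivation $\partial_B$ of
$\KK$ fixing $y$, and $\partial_B\bt=t_B$. The derivation
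\[
\tilde\partial_B=\partial_B+\xi_B\,y\partial_y,\qquad\xi_B=-\partial_BW/W',
\]
fixes $W$ and preserves $K$. We write $\nabla_B$ and $\tn_B$ for the corresponding
covariant derivatives. Let $\mathfrak d$ be the Lie algebra spanned over $K$ by
$\partial_W$ and all $\tilde\partial_B$.

Choose an orthogonal basis $v_i$ of $L_\Q$ and write $\tn_i$ for $\tn_{v_iy}$. Reduction
modulo $\m$ shows that
\[
\mathbf e=(\omega,\tn_1\omega,\dots,\tn_\rho\omega,\tn_1^2\omega)
\]
is a basis of $V\otimes\A$. Let $V_K$ be its span over $K$. For the rest of this section
we assume $\rho\ge4$.

\subsection{The Picard--Fuchs system}
\begin{proposition}\label{prop:V}
The space $V_K$ is stable under $\mathfrak d$, and $\langle V_K,V_K\rangle\subset K$.
\end{proposition}

\begin{proof}
We adapt B\"acklund's argument that contact transformations of curves in dimension at
least three are point transformations.

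\emph{Step 1: $\tilde E=\mathfrak d\bt$ is a $K$-structure on $L\otimes\KK$.} Derivatives
in $s_1$ and $s_2$ show that $u\mapsto(u\bt,ut')$ is surjective after tensoring with
$\KK$. By Lemma \ref{lem:N}, the image $\bar E$ of $\tilde E$ modulo $t'$ is a
$K$-structure. Consider those $u\in\mathfrak d$ with $u\bt=n(u)\partial_W\bt$ for some
$n(u)\in\KK$. Modulo $t'$, the formula
\[
\beta(u)=[u,\partial_W]\bt\equiv u\partial_W\bt-n(u)\partial_W^2\bt
\]
defines a $K$-linear surjection from these $u$ onto $\bar E$. Moreover
\[
[u,v]\bt\equiv n(v)\beta(u)-n(u)\beta(v).
\]
The left side lies in $\bar E$, and $\dim\bar E\ge2$. Hence $n(u)\in K$, as required.

\emph{Step 2: the metric.} Let $\mathfrak v=\{v\in\mathfrak d:v\bt=0\}$. It preserves
$\tilde E$, because $v(u\bt)=[v,u]\bt$. We will use the following fact for $d=2,3$.
\begin{itemize}
\item[($*$)] Suppose that a $\mathfrak v$-stable subspace of $\Sym^dL\otimes\KK$ contains
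all products of $d$ pairwise orthogonal vectors of $\N_K$, or all products of $t'$ with
$d-1$ such vectors. Then it contains all traceless tensors.
\end{itemize}
Indeed, its reduced echelon basis has entries killed by $\mathfrak v$. The direction of
$t'$ is a generic point of $\PP(L_\C)$ over the field of such elements. So the subspace
contains all products of $d$ general pairwise orthogonal vectors, and these span the
traceless tensors.

The dual $\tilde E^*$ contains $\N_K/W'$. Apply ($*$) to the span of the kernel of the
trace $\Sym^2\tilde E^*\to\KK$. The image of the trace is then a line over $K$, and by
Lemma \ref{lem:N} it is $K(W')^{-2}$. This line is $\mathfrak v$-stable, so
$\mathfrak vW'\subset KW'$. We conclude that $E=\tilde E/W'$ is $\mathfrak v$-stable and
self-dual, and that $\N_K=e^\perp$ for $e=t'/(W')^2\in E$.

\emph{Step 3.} As a function of $s_1$, the vector $\omega$ is an immersion into the light
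cone. Its metric $g_{ij}=\langle\omega_i,\omega_j\rangle$, where $\omega_i=\tn_i\omega$,
has entries in $K$. Let $\nu$ be the null normal with $\langle\nu,\omega\rangle=1$. The
structure equations are
\[
\tn_i\omega_j=\Gamma_{ij}^k\omega_k-P_{ij}\omega-g_{ij}\nu,\qquad
\tn_i\nu=P_i^k\omega_k.
\]
By the Gauss equation, $P$ is the Schouten tensor of $g$. So all coefficients lie in $K$,
and $\omega,\omega_i,\nu$ span $V_K$. Finally, $\mathfrak d$ is spanned by $\mathfrak v$
and the $\tilde\partial_i$. Stability under $\mathfrak v$ follows from
$\nabla_{\mathfrak v}\omega\subset K\omega$ and
$[\mathfrak v,\tilde\partial_i]\subset\mathfrak v$.
\end{proof}

We record three consequences. First, the $W$-derivatives of $\omega$ span $V_K$, because
at $Q=0$ the curve $t$ has generic jets. Pairing with these derivatives shows, for
$\eta\in V\otimes\KK[\log y]$, that
\begin{equation}\label{eq:crit}
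\nabla_W\eta\in V_K\ \text{ and }\ \eta_2\in KW'\quad\Longrightarrow\quad\eta\in V_K.
\end{equation}
Second, let $Z$ be the kernel of $\nabla_W$ on $V\otimes\KK[\log y]$. It has a $\kk$-basis
of $\rho+2$ elements of $V\otimes\A[\log y]$, and contains $\pt=(0,0,1)$ and
$\epsilon_\delta=(0,\delta,-(\delta,t))$ for $\delta\in L$. By \eqref{eq:crit},
$\epsilon_v\in V_K$ whenever $v\perp L_Y$. Third, an element of $V_K$ with entries in
$\A[\log y]$ has $\mathbf e$-coordinates in $K\cap\A$. So congruences modulo $V_K$ between
vectors with such entries survive specialization.

\subsection{Primitives}
In this subsection, congruences between $V$-valued series are modulo $V_K$.

\begin{proposition}\label{prop:eta}
For $\gamma\in H^4(Y)$ there is $\eta_\gamma\in V\otimes\A[\log y]$, linear in $\gamma$ and
with last component $S_\gamma$, such that
\[
\nabla_W\eta_\gamma\equiv0,\qquad\tn_B\eta_\gamma\equiv(\gamma\cdot a)\,\pt
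\]
for every admissible $B$ with interior part $a$. Moreover
$\eta_{\iota_*\delta}\equiv\epsilon_\delta$ for $\delta\in L$.
\end{proposition}

\begin{proof}
Call $p\in\kk[W]$ good if both $p$ and $\gamma\circ p$ are relative vectors. This is a
finite set of linear conditions, so we may choose $p\ne0$ with $p$ and $Wp$ good. Put
$\phi=S_{\gamma\circ p}\in R_\kk W'$. By \eqref{eq:b},
\begin{equation}\label{eq:e1}
p\,t_\gamma=(t',S_{\gamma p})+\phi'.
\end{equation}
Differentiate \eqref{eq:b} for $(\gamma,p)$ by $B$, differentiate it for $(\gamma,B)$ by
$p$, and subtract. We find that
\[
pS_{\gamma B}-(t_B,S_{\gamma p})-S_{\gamma\circ p,B}+S_{\gamma\circ B,p}
\]
is a constant plus $S_C$, for a relative $C$ of degree two. The constant is
$-F_{\gamma pa}=0$. Also $\gamma\circ B=(\gamma\cdot a)\pt$, and $S_{\pt,p}+p\in R_\kk W'$
by \eqref{eq:pt}. Therefore
\begin{equation}\label{eq:e2}
p(S_{\gamma B}-\gamma\cdot a)-(t_B,S_{\gamma p})-\partial_B\phi\in R_\kk W'.
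\end{equation}

Put $\eta^p=(0,-S_{\gamma p}/p,S_\gamma-\phi/p)$ and
$\alpha=\nabla\eta^p-d(\gamma\cdot\log Q)\,\pt$. We regard $\alpha$ as a closed one-form on
$\mathfrak d$ with values in $V_K\otimes_K(\KK[\log y]/K)$. By \eqref{eq:e1} and
\eqref{eq:e2}, $\langle\alpha,\omega\rangle=0$. Closedness then shows that the component
of $\alpha$ in $\omega^\perp/\omega=E$ has the form $\Theta(d\bt/W')$, where $\Theta$ is a
symmetric form on $E$ with values in $\KK[\log y]/K$.

We claim that $\Theta(e,\sigma)=0$ for $\sigma\in\N$. Lift $\sigma$ to
$\hat\sigma=(\sigma_0,\sigma,0)\in V_K$. By \eqref{eq:e1},
\[
\langle\nabla_W(p\eta^p),\hat\sigma\rangle
=-(t_{\gamma p},\sigma)/W'-\sigma_0\,\partial_Wp\,S_\gamma.
\]
Differentiating \eqref{eq:b} for two vectors of degree zero by $\gamma$ shows that
$g\mapsto(t_{\gamma g},\sigma)/W'$ is a derivation modulo $K$. So modulo $K$ the right
side is $c\,\partial_Wp$, with $c$ independent of $p$. Next, $\eta^p$ and $\eta^{Wp}$ have
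the same pairings modulo $K$ with $\omega$ and its first derivatives. They therefore
agree modulo $V_K$ and multiples of $\omega$. Comparing the displayed equation for $p$
and $Wp$ gives $\langle\nabla_W\eta^p,\hat\sigma\rangle\in K$, which is the claim.

Add a multiple of $\omega$ to $\eta^p$ to make $\Theta$ traceless. Closedness of $\alpha$,
evaluated on $\mathfrak v\times\mathfrak d$, says that the derivatives of $\Theta$ along
$\mathfrak v$ are multiples of the metric. They are traceless, so they vanish. Thus the
kernel of $\Theta$ in $\Sym^2E$ is $\mathfrak v$-stable, and $\Theta=0$ by ($*$). Now
$\alpha=\alpha_0\omega$ with $\alpha_0\wedge d\bt=0$, so $\alpha=0$.

Write the elements of $\mathbf e$ as $P\omega$, where $P$ is $1$, $\tn_i$ or $\tn_1^2$. Define
$\eta_\gamma$ by $\langle\eta_\gamma,P\omega\rangle=-P(S_\gamma/W')$. It is congruent to
the solution just found and has entries in $\A[\log y]$. The last assertion follows from
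\eqref{eq:pt} and \eqref{eq:crit}.
\end{proof}

Let $f\in V\otimes\A[\log y]$ be the solution of $\nabla_Wf=\omega$ whose components have
no constant term.

\begin{proposition}\label{prop:f}
Let $A,B$ be admissible.
\begin{enumerate}
\item Suppose that $B$ has constant interior part, and define
$\gamma\in H^4(Y)\otimes\Lambda$ by $\gamma\cdot c=F_{ABc}+F_{\partial_AB,c}$. Let $\zeta$
be the primitive of $\nabla_A\nabla_B\Omega$ without constant terms. Then
$z=\nabla_A\nabla_Bf-\zeta$ lies in $Z$, and $\tn_A\tn_Bf\equiv z+\eta_\gamma$.
\item Modulo $Z+V_K$, we have $\tn_Bf=\eta_{\varpi(B)}$ for relative $B$, and $\tn_Df$ is
a $\Lambda$-combination of the $\eta_\gamma$.
\item Let $g=\sum c_k\theta_k$, where the weight of $c_k$ minus $k$ is bounded below. Then
$g\Omega$ has a primitive congruent to $c_0f+\tn_Bf$ for some admissible $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We have $\zeta_0=0$ and $\zeta_1=S_{AB}+S_{\partial_AB}$, and
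$\zeta_2'=(t_A,t_B)-(t',\zeta_1)$. Proposition \ref{prop:rel} gives
$\zeta_2-S_\gamma\in RW'$. The vectors $\tn_A\tn_Bf$ and $\nabla_A\nabla_Bf$ have the same
last component, so \eqref{eq:crit} applies.

(2) The first statement is proved in the same way from \eqref{eq:a}. For the second, take
$B=\sum ks_ky^k-D$. Contact orders add up to $D\cdot\beta$, so $t_B=t'$ and
$\partial_BW=W'-W$. Hence $\tn_Bf\in W\omega+Z$.

(3) Put $C=g-c_0$ and $B=\hat C$. The coefficient of $y^k$ in $t'$ has weight at least
$|k|$, so $B$ is admissible. By \eqref{eq:a}, a primitive of $g\Omega$ is
$c_0f+\tn_Bf+(S_C-\xi_B,0,0)$. The last term lies in $V_K$ by \eqref{eq:crit}.
\end{proof}

\section{Generalized functional invariants}\label{sec:mod}

\subsection{Set-up}
Suppose that $L\subset\operatorname{Pic}(D)$. Let $M=U\oplus L$, of signature $(2,\rho)$.
Identify $M_\C$ with $V$ by multiplying $H^{2j}$ by $(2\pi i)^j$. Let $\mathbb D$ be the
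component of $\{x\in M_\C:\langle x,x\rangle=0,\ \langle x,\bar x\rangle>0\}$ which
contains $e^\bt$ near the large volume limit. Let $\Ot(M)$ be the group of isometries
preserving $\mathbb D$ and acting trivially on $M^\vee/M$.

A modular form of weight $n$ is an invariant function on $\mathbb D$, homogeneous of
degree $-n$. Holomorphic forms are required to be holomorphic at the cusps. Their Fourier
expansions are supported in the closed positive cone, so we can define
\[
\Phi(\omega)=(W')^n\sum_{\ell\in L^\vee}a_\ell\,e^{(\ell,\bt)}\in\A,\qquad
e^{(\ell,\bt)}=Q^{\iota_*\ell}e^{(\ell,t)}.
\]
This substitution is injective on Fourier series. To see this, look at the terms of
lowest degree in $Q$ and use the variables $s$.

\begin{theorem}\label{thm:mod}
If $\rho\le16$, then $\Phi(\omega)\in R$ for every holomorphic modular form $\Phi$ for
$\Ot(M)$.
\end{theorem}

The proof occupies this section. We may take $\mathbb L=H_2(Y,\Z)/\mathrm{tors}$.

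\subsection{A family over a Shimura curve}
\begin{lemma}\label{lem:fam}
Let $e_1,e_2\in L^\vee$. After a small deformation of $(Y,D)$, there exist:
\begin{enumerate}
\item a primitive lattice $L\subset L'\subset\operatorname{Pic}(D)$ of rank $18$ whose
projection to $L^\vee$ contains $e_1$ and $e_2$;
\item a smooth very ample curve $G\subset D$ with class in $L'$;
\item a smooth projective fourfold $\mathcal Y$ over a curve $\Sigma$, with general fibre
a deformation of $Y'=\operatorname{Bl}_GY$, and a divisor $\mathcal D\subset\mathcal Y$
extending $D$ which is a smooth non-isotrivial family of $L'$-polarized $K3$ surfaces.
\end{enumerate}
\end{lemma}

\begin{proof}
Lift $e_j$ to $H^2(D,\Z)$ so that their projections to $L^\perp_\Q$ span a nondegenerate
plane. We have $\rk L^\perp\ge6$. By weak approximation on the Grassmannian, there is a
primitive $T\subset L^\perp$ of rank three satisfying the following open conditions.
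\begin{itemize}
\item It has signature $(2,1)$, and $T_{\mathbb R}$ contains a plane close to the period
plane of $D$.
\item At one odd prime $p\nmid\operatorname{disc}L$ with $U^3\subset L^\perp\otimes\Z_p$, it
is isometric to $\langle p,-p\varepsilon,p^2\rangle$, where $\varepsilon$ is a nonsquare
unit.
\item At the primes dividing $\operatorname{disc}L$, the functionals $(e_j,\cdot)|_T$ come
from $L^\perp$. This holds near any nondegenerate $T$ orthogonal to $e_1,e_2$.
\end{itemize}
Then $T$ is anisotropic and contains no root, that is, no vector of square $-2$. We can
also move $e_j$ into $T^\perp$ by adding an element of $L^\perp$.

Consider a $K3$ surface with period in $T_\C$. A root in its Picard lattice projects to a
nonzero vector of $(T^\perp)^\vee$ of square at least $-2$. The walls orthogonal to such
vectors are locally finite in the positive cone. Adding a general element of
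$T^\perp\cap L^\perp$ to $e_1$, we ensure that no wall contains $L+\Z e_1$. Choose a
primitive $L'\subset T^\perp$ of rank $18$ containing $L,e_1,e_2$.

Deformations of $(Y,D)$ are unobstructed \cite{Ia}. Their period map is a submersion to
the $L_Y$-polarized period domain, since $H^1(T_D)\to H^2(T_Y(-D))$ is dual to
$H^{1,1}(Y)\to H^{1,1}(D)$; compare \cite{Be}. So there is an algebraic family of pairs
over a curve which dominates the Shimura curve of $T$. That Shimura curve is compact. We
freely replace the base by finite covers.

Choose the class of $G$ in $L'$ off the walls through $H|_D$. For $m\gg0$, the class
$mH|_D-G$ lies on no wall and is the restriction of an ample class $H'$ on $Y'$. By the
Torelli theorem and surjectivity of the period map, the $K3$ surfaces extend to a smooth
family $\mathcal D$ over a complete curve $\Sigma$, with $H'$ relatively ample.

It remains to extend the generic fibre $Y'_\eta$. Embed it by a high multiple of $H'$.
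Near $c\in\Sigma$, use coordinates $x_i$ lifting a basis of sections on $\mathcal D$, and
coordinates $u_j$ vanishing on $D_\eta$ whose differentials generate an extension to
$\mathcal D$ of the twisted conormal bundle. Near a point of $\mathcal D_c$ at which
$du_1$ generates, $Y'_\eta$ satisfies equations
\[
g_i(x)+O(u)=0,\qquad b(x)u_j-c_j(x)u_1+O(u^2)=0\quad(j>1).
\]
Here the $g_i$ are local equations of $\mathcal D$ and $b$ is a unit. The error terms may
have poles at $c$. Substitute $u=\lambda^a\tilde u$, with $\lambda$ a uniformizer at $c$ and
$a\gg0$, and divide the second set of equations by $\lambda^a$. The error terms then vanish
at $c$, so the closure of $Y'_\eta$ is smooth along $\mathcal D_c$. This is needed at only
finitely many $c$. Finally, resolve singularities away from $\mathcal D$.
\end{proof}

The next lemma allows us to return from $Y'$ to $Y$.

\begin{lemma}\label{lem:blow}
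Let $x^{-1}$ be the Novikov variable of an exceptional line of $Y'$. Then
\[
F_{Y'}(s)=F_Y\big(s+G\log(1+xy)\big)+\sum_{k\ge1}\frac{(-1)^{k-1}}{k^2}x^{-k}(G,s_k),
\]
where $s=\sum s_ky^k$ with arbitrary $s_k\in H^{\mathrm{ev}}(D)$.
\end{lemma}

\begin{proof}
Degenerate $Y'$ to $Y\cup_DP$, where $P$ is the blow-up of $\PP(N\oplus\mathcal O)$ along
$G$ in the outer section. The curve $G$ is not rational. So for genus zero maps to $P$
with nonconstant projection to $D$, the two-form of $D$ gives a surjective cosection, and
the invariants vanish \cite{KL}.

For fibre classes, all evaluation maps to $D$ coincide. By dimension, only two kinds of
curves contribute. The totally ramified covers of a full fibre act as the identity in the
degeneration formula. The $k$-fold covers of either component of a singular fibre, with
one marking and insertion $\delta$, contribute $(-1)^{k-1}k^{-2}(G,\delta)$
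\cite[Proposition 5.2]{GPS}. The degeneration formula gives the result.
\end{proof}

\subsection{A Borcherds lift}
In this subsection we work with $(Y',D)$, the lattice $L'$ and $M'=U\oplus L'$. By
\cite[Theorems 1 and 2 and \S0.2]{KMPS}, which build on \cite{MP}, the fibre class
potential of $\mathcal D$, restricted to lifts of $L'$, is
\[
F_{\mathcal D}=\text{cubic}+\sum_{\ell\cdot H'>0}c_\ell(\ell^2/2)\,
\operatorname{Li}_3\big(e^{(\ell,\bt)}\big).
\]
Here the $c_\ell(n)$ are the coefficients of the Noether--Lefschetz series divided by
$\eta^{24}$. This is a weakly holomorphic form of weight $-10$ for the Weil representation
of $L'$. Its coefficient $c_0(-1)$ is minus the degree of the Hodge bundle, so it is
nonzero.

By Bol's identity, the $n^{11}c_\ell(n)$ are the coefficients of a form of weight $12$
without constant term. Its singular additive lift \cite[Theorem 14.3]{Bo} is a meromorphic
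modular form of weight $20$ for $\Ot(M')$, with expansion
\[
\Psi=\sum_{\ell\cdot H'>0}\ \sum_{j\ge1}j^{19}(\ell^2/2)^{11}c_\ell(\ell^2/2)\,
e^{j(\ell,\bt)}=(\Delta/2)^{11}F_{\mathcal D}.
\]
Here $\Delta$ is the Laplacian of $L'$. The form $\Psi$ has poles along the hyperplanes of
the roots of $U$, so $\Psi\ne0$.

\begin{proposition}\label{prop:jets}
The Taylor coefficients of $\Psi$ at $\omega$, in the linear coordinates given by
$\mathbf e$, lie in $K$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:rel} to the fibre classes of $(\mathcal Y,\mathcal D)$, with
$s_k$ in a fixed lift of $L'_\C$. Record curve classes by their degrees on rational
extensions of the divisors of $Y'$, with $H'$ extended to a relatively ample class. This
enlarges the Novikov lattice by finite index, which does not affect \eqref{eq:Kr}.

The series $t$ of $\mathcal Y$ restricts on a general fibre to the series $t$ of $Y'$. So it
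has no $H^0$ component, and its $H^2$ component is $t$ plus a multiple of the fibre class.
Its higher components do not contribute to $(t'*S_B,S_C)$, since $c_1(\mathcal D)$
vanishes on fibre classes.

Take $\sigma,\tilde\sigma\in\N$ with $(\sigma,\tilde\sigma)=0$. For $g,h$ in a subspace of
finite codimension of $R_\kk$, Lemma \ref{lem:N} gives $g\sigma=S_B$ and
$h\tilde\sigma=S_C$. The vectors $t',\sigma,\tilde\sigma$ are pairwise orthogonal, so the
multiples of the fibre class also drop out. Therefore
\[
\oint gh\;\partial^3F_{\mathcal D}(t',\sigma,\tilde\sigma)
=-(\varpi(B),\varpi(C))_{\mathcal Y}.
\]
The right side has finite rank, whatever the singular fibres of $\mathcal Y$ are. By
\eqref{eq:Kr}, $W'\partial^3F_{\mathcal D}(e,\sigma,\tilde\sigma)\in K$. The tensors in
$\Sym^3E$ on which $W'\partial^3F_{\mathcal D}$ takes values in $K$ form a
$\mathfrak v$-stable subspace. By ($*$), it contains all traceless tensors.

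By Proposition \ref{prop:V}, the Taylor coefficients at $\omega$ of a homogeneous function
$\varphi$ on the light cone are obtained from $\varphi(\omega)$ by operators in
$K\langle\tilde\partial_1,\dots,\tilde\partial_{18}\rangle$. Hence orthogonally invariant
differential operators have coefficients in $K$. Regard $F_{\mathcal D}$ as homogeneous of
degree two. Then the traceless third derivative on $\omega^\perp/\omega$ is invariant, and
so is $\Delta^{11}$, since $11-18/2=2$ \cite{GJMS}. Both are computed from any homogeneous
extension to $V$.

The triple divergence of the first operator is a nonzero multiple of $\Delta^3$. So
$\Delta^{11}$ lies in the left ideal generated by its components over $\KK$, and hence, by
linear algebra, over $K$. It follows that $\Psi(\omega)\in K$, and then that all Taylor
coefficients lie in $K$.
\end{proof}

\subsection{Meromorphy}
The stabilizer of $\Psi$ in $\mathfrak{so}(M'_\C)$ is a proper subalgebra normalized by
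$\Ot(M')$. It is zero by Borel density. So the stabilizer $\Gamma$ of $\Psi$ in
$O^+(M'_{\mathbb R})$ is discrete, and contains $\Ot(M')$ with finite index. Put
\[
\mathcal P=\Gamma\backslash\big(\mathbb D\times\{\text{bases of }M'_\C\}\big).
\]
Up to a finite quotient, this is the frame bundle of the automorphic flat bundle over the
punctured Hodge bundle. It is therefore a quasi-affine variety. By the Koecher principle,
regular functions on $\mathcal P$ have Fourier expansions in the closed positive cone. So
they can be evaluated at $e^\bt(\omega,\mathbf e)$, with values in $\A$.

\begin{lemma}\label{lem:P}
These values lie in $K$, both for $(Y',L')$ and for $(Y,L')$.
\end{lemma}

\begin{proof}
Consider the following rational functions of $(x,b)\in\mathcal P$: the Gram matrix of the
basis $b$, the coordinates of $x$ in it, and the derivatives $(X_1\cdots X_r\Psi)(x)$, where
each $X_j\in\mathfrak{so}(M'_\C)$ has the form $b_k\wedge b_l$. Their values for $Y'$ lie in
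$K$ by Propositions \ref{prop:V} and \ref{prop:jets}.

We claim that they separate general points. Two points with equal values differ by some
$g\in O(M'_\C)$ with $\Psi\circ g=\Psi$ on an open set. Such $g$ cannot vary continuously,
since the stabilizer in the Lie algebra is zero. So a component of this algebraic
equivalence relation which dominates $\mathcal P$ is generically finite over both factors,
and is locally the graph of one $g$. Its monodromy shows that $g$ conjugates a finite index
subgroup of $\Gamma$ into $\Gamma$. Hence $g$ normalizes $\mathfrak{so}(M'_\Q)$, so it is a
scalar multiple of a rational similitude. The scalar is real because the signature is
$(2,18)$. Thus $g\in\Gamma$, proving the claim.

Every regular function is therefore a quotient of two polynomials in the listed functions.
The algebra of these polynomials is stable under scaling $x$ and under constant changes of
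the basis $b$. Substitution is injective on Fourier series, so we can choose a denominator
with nonzero value. This proves the lemma for $Y'$.

By Lemma \ref{lem:blow}, the Fourier monomials, the superpotential and the frame for $Y'$
are those for $Y$ at $s+G\log(1+xy)$, expanded in $x^{-1}$ instead of $x$. Thus, to each
order in the variables $Q,s$ of $Y$, the value $a$ is the same Laurent polynomial in $x,y$,
divided by a power of $1+xy$. Denominators arise only from the frame, because
$\ell\cdot G\ge0$ on the positive cone. Their order is therefore bounded by some $r$.

Put $W_0=W|_{y=-1/x}$. To each order, $W-W_0$ is a Laurent polynomial divisible by $1+xy$.
So $a(W-W_0)^r$ has Laurent polynomial coefficients, and its Hankel matrix in
\eqref{eq:Kr} is the same for both expansions. Equivalently, the two Hankel matrices of $a$
differ by a residue at $y=-1/x$, which has rank at most $r$. Their entries lie in the domain
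of series in $Q,s$ over $\C[x^{\pm1}]$. So finite rank passes from $Y'$ to $Y$ at the shifted
point. Now set $x=0$.
\end{proof}

\begin{lemma}\label{lem:mero}
For $(Y,L)$, we have $\Phi(\omega)\in K$ for every holomorphic modular form for $\Ot(M)$.
\end{lemma}

\begin{proof}
Define $\mathcal P_L$ like $\mathcal P$, using $M$ and $\Ot(M)$. Adjoining a basis $(v)$ of
$L'\cap L^\perp$ defines a morphism $\mathcal P_L\to\mathcal P$. Specialize $s_k$ to $L_\C$.
Since the $\epsilon_v$ lie in $V_K$, Lemma \ref{lem:P} shows that the pullbacks of regular
functions have values in $K$. By the argument of that lemma, it is enough to show that these
morphisms are jointly injective as $e_1,e_2$ range over representatives of $L^\vee/L$.

So let $g\in O^+(M_{\mathbb R})$ satisfy $g\oplus1\in\Gamma$ for each of these $L'$. Then
$g\oplus1$ is a scalar multiple of a rational matrix and fixes a nonzero rational vector.
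Hence it is rational. For roots $\delta,\delta'$ of $M'$, the product of the reflections in
$(g\oplus1)\delta$ and $\delta'$ lies in $\Gamma$, so its trace is an algebraic integer. The
trace is $16+\langle(g\oplus1)\delta,\delta'\rangle^2$, so this pairing is an integer.

The roots $(1,\ell,\ell^2/2+1)$ generate $M'$. Indeed, the pairings on $L'$ have no common
divisor, as $\rk L'>11$. Thus $\langle(g\oplus1)M',M'\rangle\subset\Z$. It follows that
$\langle(g-1)x_1,x_2\rangle\in\Z$ for all $x_j$ in the projection of $M'$ to $M^\vee$.
Varying $e_1,e_2$ gives $(g-1)M^\vee\subset M$. The same holds for $g^{-1}$, so
$g\in\Ot(M)$.
\end{proof}

\subsection{Holomorphy}\label{sec:ord}
Consider a meromorphic map from a disc to an arithmetic quotient of $\mathbb D$, and a point
$u$ of the disc. After a finite base change, Deligne's canonical extension on a toroidal
compactification pulls back to a self-dual lattice in the flat bundle. The lattice has a
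logarithmic connection and is filtered by subbundles. It defines a valuation $\ord_u$,
normalized by $\ord_u(W-u)=1$. Holomorphic modular forms generate a power of the extended
Hodge bundle \cite{Mu}, so
\begin{equation}\label{eq:ord}
\min_\Phi\frac{\ord_u\Phi(\omega)}{\operatorname{weight}\Phi}=-\ord_u\omega.
\end{equation}
Over $\C$, the form $\omega\,dW$ is locally square integrable if and only if
$\ord_u\omega>-1$ \cite{Sc}.

\begin{proof}[Proof of Theorem \ref{thm:mod}]
Work first with $(Y,L')$. By Lemma \ref{lem:P}, $V_K$ is the pullback of the automorphic
flat bundle. Extend $\kk$ so that $u$ is rational, and suppose that
$\alpha=\ord_u\omega>0$.

The derivation $\tilde\partial_B+(\partial_Bu)\partial_W$ kills $W-u$, so it preserves the
canonical lattice. Applying it to $\omega$ shows that $t_B/W'$ is congruent modulo $t'$ to
an element of $E$ of order at least $\alpha$. Let $\sigma\in\N_K$ have order greater than
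$-1-\alpha$. Then each $(\sigma,t_B)/W'\in K$ has order greater than $-1$, so it is regular
at $u$. Hence $r\sigma\in\N$ for some $r\in R_\kk$ with $r(u)\ne0$. By Lemma \ref{lem:N},
the pairing of two such vectors is regular at $u$.

The form on the reduction of the hyperplane $\N_K\subset E$ is nonzero. Using a basis of
eigenvectors for the inertia group of the base change, we find
$\sigma,\tilde\sigma\in\N_K$ with
$\ord_u(\sigma,\tilde\sigma)=\ord_u\sigma+\ord_u\tilde\sigma$. Multiply them by powers of
$W-u$ so that both orders lie in $(-1-\alpha,-\alpha]$. Their pairing then has a pole, which
is a contradiction.

By \eqref{eq:ord}, the holomorphic forms for $\Gamma$ have values in $R$. This remains true
after specializing $s_k$ to $L_\C$. The induced map of Baily--Borel compactifications is
finite, so each form for $\Ot(M)$ is integral over the restrictions of forms for $\Gamma$.
Its value lies in $K$ by Lemma \ref{lem:mero}, and $R_\kk$ is normal. So the value lies in
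$R_\kk\cap\A=R$.
\end{proof}

\section{Gluing}\label{sec:glue}

\subsection{Set-up}
Let $X$ degenerate to $X_1\cup_DX_2$, with $\rho=\rk L\le16$. The monodromy on $H^2(X)$ is
unipotent and of finite order, hence trivial. By the Clemens--Schmid sequence and duality,
with rational coefficients,
\begin{align*}
H^2(X)&=\{(a_1,a_2):a_1|_D=a_2|_D\}/(D,-D),\\
H^4(X)&=\{(\gamma_1,\gamma_2):\gamma_1\cdot D=\gamma_2\cdot D\}/
\{(\iota_*\delta,-\iota_*\delta):\delta\in L_\Q\}.
\end{align*}
In particular $h=b_2(X_1)+b_2(X_2)-\rho-1$. Choose a linear lift $a\mapsto(a_1,a_2)$ taking
a sufficiently ample class $H$ to an ample pair. For both components we use
$\mathbb L=(H_2(X_1)\oplus H_2(X_2))/\mathrm{tors}$. The lift maps $\mathbb L$ to
$H_2(X,\Q)$. Let $\Lambda_X$ be the Novikov ring of the image, and $\kk_X$ its completed
fraction field.

The genus zero degeneration formula \cite{Li} is a sum over trees. It says that the
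potential $F_X$ is the critical value of
\[
F_{X_1}(s^1)+F_{X_2}(s^2)-\sum_{k\ge1}\frac1k(s^1_k,s^2_k).
\]
The critical point is found by iteration. It is unique and $L_\C$-valued, and $s^i_k$ has
weight at least $k$. As the two normal bundles are inverse, the critical point equations
read
\begin{equation}\label{eq:match}
\bt_{X_1}(y)=\bt_{X_2}(y^{-1}).
\end{equation}
We specialize the constructions for both components to this point and to $\Lambda_X$, using
the variable $y^{-1}$ for $X_2$. This gives one series $\bt$ and two subrings $R_1,R_2$ of
$\Lambda_X\{y^{\pm1}\}$, with fields of meromorphic functions $K_1,K_2\subset\KK$.

We have $R_1+R_2=\Lambda_X\{y^{\pm1}\}$ and $W_1W_2\equiv1$ modulo $\m$. Successive
approximation gives $W_1W_2=r_1r_2$ with $r_i\in R_i$ congruent to $1$. Put $w=W_1/r_1$. Then
\[
R_1=\Lambda_X\{w\},\qquad R_2=\Lambda_X\{w^{-1}\},\qquad K_1\cap K_2=\kk_X(w).
\]
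So the two discs glue to $\PP^1$. The approximation stays among series whose $y^k$
coefficient has weight at least $|k|$. Hence Proposition \ref{prop:f}(3) applies to the
powers of $w$ on the first disc and of $w^{-1}$ on the second. From now on
$\omega=\Omega/dw$.

\subsection{Functional invariants}
\begin{theorem}\label{thm:glue}
For every holomorphic modular form $\Phi$ of weight $n$ for $\Ot(M)$, the series
$\Phi(\omega)$ is a polynomial in $w$ of degree at most $2n$. These polynomials are the
generalized functional invariant of a family satisfying Theorem \ref{thm:B}(1) and (2).
\end{theorem}

\begin{proof}
By Theorem \ref{thm:mod} and \eqref{eq:match}, $\Phi(\omega)\in R_1\cap w^{2n}R_2$. This is
the first statement. The polynomials define a $\kk_X(w)$-point of
$\Ot(M)\backslash\mathbb D$. It avoids the boundary because $e^\bt$ lies in the open torus
of a toroidal chart.

\emph{The fibres.} If $L^\perp=U\oplus\check L$, embed $M$ in the $K3$ lattice as
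$\check L^\perp$. In general take a maximal even overlattice of $M$. It has rank at most
$18$ and its discriminant group has at most three generators, so it embeds primitively
\cite{Ni}. In both cases $\Ot(M)$ extends by the identity on the orthogonal complement.

The Galois group of $\overline{\kk}_X(w)$ is projective, so over this field our point lifts
to the quotient stack. By the Torelli theorem it defines a $K3$ surface with a two-form
$\omega$, polarized by the complement. Here the Galois action is corrected by reflections,
if necessary, so as to preserve the ample cone; this does not affect the transcendental
lattice. Choose a smooth projective model over $\PP^1$ and spread it out over a finitely
generated subfield $\C(\mathcal S)\subset\overline{\kk}_X$. This gives $X^\vee$, and the
inclusion of fields is the mirror map $\mu$.

\emph{The three-form.} By \eqref{eq:ord}, $\ord_u\omega\le0$ on the first disc. We claim that
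$\ord_u\omega>-1$. Suppose not. Choose $\Phi_0$ of even weight $n$ with constant Fourier
coefficient $1$. Then $\Phi_0(\omega)\equiv w^n$ modulo $\m$, so by \eqref{eq:ord} it is
$(w-u)^n$ times a unit. It follows that $\Phi(\omega)/\Phi_0(\omega)^j\in R_1$ for every
$\Phi$ of weight $jn$.

The Fourier series of $\Phi_0$ lies in the completed local ring of the Baily--Borel
compactification at the cusp. So it is a power series in these ratios, and
$\Phi_0(\omega)/(w')^n$ is a unit of $R_1$. Thus $w'$ is $w-u$ times a unit. Integrating
$dy/y=dw/w'$ gives $y\in R_1$, and then $\theta_k=y^k$ for all $k$. By \eqref{eq:pt},
\begin{equation}\label{eq:van}
(F_{X_1})_{\pt,\theta_1,\theta_{d-1}}=0\qquad\text{for all }d\ge2.
\end{equation}

On the other hand, $X_1$ is uniruled. Consider the rational curves of minimal $H$-degree
through a very general point. Those of a given class, with $D$-degree $d\ge2$, form a proper
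family of dimension $d-2$. None of them has a single point over $D$, because $(X_1,D)$ has a
logarithmic volume form. Put the marked point at $\infty$. The equation of $D$ becomes a
centred monic polynomial, which defines a morphism from the family to $\PP(2,\dots,d)$.

This morphism is finite. Otherwise we would obtain a ruled surface with three disjoint
sections, one of which is contracted and so has negative square. The morphism is therefore
surjective, and some curve has contact orders $(1,d-1)$. Such curves are unobstructed, as
they pass through a very general point, and no expanded target occurs. So the terms of
lowest degree in \eqref{eq:van} are positive counts. This contradiction proves the claim.

The same argument applies to the second disc. Hence $g(w)\Omega$ is locally square
integrable exactly where $g$ is regular, so $\pi_*K_{X^\vee}=\mathcal O_{\PP^1}\Omega$.
Clearly $h^{1,0}=0$. If there were a nonzero holomorphic two-form, $\Omega$ would be its
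product with a holomorphic one-form on $\PP^1$. So $h^{2,0}=0$.
\end{proof}

\subsection{Periods}
\begin{theorem}\label{thm:periods}
There is an isomorphism of filtered connections from the quantum connection of $X$ to
$\mu^*\mathcal H$ which sends $1$ to $\Omega$. For a nonzero constant $\kappa$ and all
$a,b,c\in H^2(X)$,
\[
\int_{X^\vee}\Omega\wedge\nabla_a\nabla_b\nabla_c\Omega
=\kappa\,\partial_a\partial_b\partial_cF_X.
\]
\end{theorem}

\begin{proof}
We apply Section \ref{sec:per} to both components, using a nondegenerate lattice
$L'\supset L$ of rank $\rho'\ge4$, and then specialize. The derivation $\partial_a$ is
induced on the $i$-th component by the admissible vector
$(a_1,a_2)+\sum\partial_as^i_k\,y^k$. From now on $\nabla_a$ is taken at fixed $w$. It
differs from the derivative at fixed $W_i$ by an $R_i$-multiple of $\nabla_{W_i}$, which does
not affect the congruences in Propositions \ref{prop:eta} and \ref{prop:f}.

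\emph{Step 1: the transcendental part.} Let $V_0\subset V_{K_1}\cap V_{K_2}$ be the
$\kk_X(w)$-span of all derivatives of $\omega$. Its span over $\KK$ corresponds to the
smallest constant subspace containing $e^\bt$. This subspace is $U\oplus L_0$, where $L_0$ is
spanned by $N$, the classes $a_1|_D$ and the coefficients of $t$. It is rational, and it is
nondegenerate because $L_0$ contains an ample class. Pairings on $V_0$ lie in
$K_1\cap K_2$, so $\dim V_0=2+\dim L_0$. The functional invariant lies in the special
subvariety defined by $U\oplus L_0$, so $\rk\mathbb T\le\dim V_0$. Hence $V_0$ is the de Rham
realization of $\mathbb T$.

Consequently $\mu^*\mathcal H$ is obtained by extension of scalars from the parabolic
cohomology $\mathsf H\subset V_0\,dw/\nabla V_0$. This consists of the classes which are
formally exact at every point of $\PP^1$. The variation $\mathcal H$ is polarized, and it is
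a summand of $H^3(X^\vee)$ containing $H^{3,0}$ \cite{Zu}.

\emph{Step 2: a map from the quantum connection.} Put
\[
\mathbf H_i=\{\eta\in V\otimes\KK[\log y]:\nabla_w\eta\in V_{K_i}\}/V_{K_i},\qquad
\mathbf H=(\mathbf H_1\oplus\mathbf H_2)/Z,
\]
where $Z$ maps diagonally. A class in $\mathsf H$ with a primitive
$\eta\in V\otimes\KK[\log y]$ defines $(\eta,\eta)\in\mathbf H$. This assignment commutes with
$\nabla_a$. It is injective, because the orthogonal projection of $V_{K_1}\cap V_{K_2}$ to
$V_0\otimes\KK$ lies in $V_0$.

Define a linear map $H^{\mathrm{ev}}(X)\otimes\kk_X\to\mathbf H$ by
\[
1\mapsto(f,f),\quad a\mapsto\nabla_a(f,f),\quad
(\gamma_1,\gamma_2)\mapsto(\eta_{\gamma_1},-\eta_{\gamma_2}),\quad\pt\mapsto(\pt,0).
\]
The sign appears because $y\mapsto y^{-1}$ reverses $\Omega$. By Proposition
\ref{prop:eta}, the map is well defined and respects
$\nabla_a\gamma=(\gamma\cdot a)\pt$.

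The element $z$ in Proposition \ref{prop:f}(1) depends only on $\bt$, so it is the same on
both sides. Thus $\nabla_a\nabla_b(f,f)=(\eta_{\gamma_1},-\eta_{\gamma_2})$. Here
$\gamma_1\cdot D=\gamma_2\cdot D$, both being the coefficient of $\log y$ in $\zeta_2$. At the
critical point, $\partial_cF_X=(F_{X_1})_{c_1}+(F_{X_2})_{c_2}$. Differentiating twice gives
\[
\gamma_1\cdot c_1+\gamma_2\cdot c_2=\partial_a\partial_b\partial_cF_X.
\]
So $(\gamma_1,\gamma_2)$ is the quantum product of $a$ and $b$, and our map is horizontal. By
hard Lefschetz the quantum connection is generated by $1$. We therefore obtain a horizontal
map to $\mathsf H$ with $1\mapsto\Omega$.

\emph{Step 3: injectivity.} The quantum connection is an iterated extension of trivial
connections, so each nonzero submodule contains a flat section. The lowest component of such
a section is constant. The terms of Novikov degree zero show that this component is killed
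by cup product with all divisors. So every nonzero submodule contains $\pt$.

Suppose that $(\pt,0)=0$ in $\mathbf H$. Then $\pt=z_1-z_2$ with $z_i\in Z\cap V_{K_i}$. The
projection of $z_i$ to $V_0\otimes K_i$ is horizontal, so it has nonnegative order at every
point. By Theorem \ref{thm:glue}, $\langle z_i,\Omega\rangle$ has no pole on the $i$-th disc,
so its residue on the annulus is zero. This contradicts
$\langle\pt,\Omega\rangle=-dy/y$.

\emph{Step 4: surjectivity.} Let $\mathbf A_i\subset\mathbf H_i$ be spanned by $Z$, $f$, the
$\tn_Bf$ and the $\eta_\gamma$. It is stable under $\nabla_a$. Put $\rho_i=\rk L_{X_i}$.
Propositions \ref{prop:eta} and \ref{prop:f}(2) give
\[
\dim\mathbf A_i/Z\le1+(b_2(X_i)-1)+(b_2(X_i)-\rho_i).
\]

Let $\mathcal M\subset V_0$ be the module generated by $\omega$ over $\kk_X[w]$ under
$\nabla_w$ and the $\nabla_a$. The quotient $V_0/\mathcal M$ is torsion. By choosing principal
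parts, we can represent each parabolic class in $\mathcal M\,dw$, and hence by a combination
of $\nabla_a$-derivatives of the forms $w^n\Omega$, $n\ge0$. By Proposition \ref{prop:f}(3),
the class has a primitive lying in $\mathbf A_1$. The same holds for $\mathbf A_2$. So
$\mathsf H$ embeds in $(\mathbf A_1\oplus\mathbf A_2)/Z$.

The operator $\mathfrak n=\partial/\partial\log y$ maps $\mathbf A_i$ to $Z$. Let $r$ be the
dimension of its kernel on $Z$. Consider the complex
\[
\mathsf H\longrightarrow\mathbf A_1/Z\oplus\mathbf A_2/Z
\xrightarrow{\ (\mathfrak n,-\mathfrak n)\ }Z/\mathfrak nZ.
\]
The leading components of $\mathfrak nf$, $\mathfrak n\tn_{a_i}f$ and
$\mathfrak n\eta_\gamma$ are $1$, $a_i|_D$ and $\gamma\cdot D$, where $a_i\in H^2(X_i)$ is
arbitrary. So the second map has rank at least $r-(\rho'-\rho)$.

The kernel of the first map consists of classes $(z,0)$ with $\mathfrak nz=0$. Such a class
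vanishes when $z=\epsilon_v$ with $v\perp L_{X_1}$ or $v\perp L_{X_2}$. These $v$ span a space
of dimension $\rho'-(\rho_1+\rho_2-\rho)$. Altogether,
\begin{align*}
\dim\mathsf H&\le\sum_i\big(2b_2(X_i)-\rho_i\big)-(r-\rho'+\rho)
+(r-\rho'+\rho_1+\rho_2-\rho)\\
&=2h+2.
\end{align*}
So the injective map of Step 2 is an isomorphism.

\emph{Step 5: filtration and Yukawa coupling.} Since $h^{3,0}=1$, the Hodge numbers of
$\mathcal H$ are $(1,h,h,1)$. The subspace $H^{\le2j}(X)$ is spanned by the derivatives of $1$
of order at most $j$. By Griffiths transversality and a comparison of dimensions, it maps
onto the Hodge subspace of index $3-j$. Hence the Yukawa coupling is
$\partial_a\partial_b\partial_cF_X$ times the intersection number $\kappa$ of $\Omega$ with the
image of $\pt$. The orthogonal complement of the submodule $H^{\ge2}(X)$ is a submodule of
rank one, so it is spanned by $\pt$ by Step 3. Thus $\kappa\ne0$ and $\partial_a\kappa=0$.
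\end{proof}

\end{document}
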